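\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\MWIS}{\textsc{MWIS}}
\newcommand{\weight}{\mathbf{w}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\best}{\mathsf{best}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\Thr}{\mathsf{Thr}}
\newcommand{\Ram}{\mathsf{Ram}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Max Weight Independent Set in graphs with no long claws:\\ bounded clique number and beyond}
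\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Max Weight Independent Set} is conjectured to be solvable in polynomial time in graphs that exclude a fixed forest of paths and subdivided claws as an induced subgraph. We prove this for graphs that also exclude, as an induced subgraph, either a fixed split graph or a fixed join of a clique and a biclique. The result settles the conjecture of Abrishami, Chudnovsky, Dibek, Pilipczuk, and Rz\k{a}\.zewski on graphs of bounded clique number. It also contains the recent theorem of Chudnovsky and Rz\k{a}\.zewski on graphs with no large induced biclique.

With no second excluded graph, the same method gives running time $n^{\Oh(\log n)}$. This improves the best known bound even for graphs with no long induced path.
\end{abstract}

\section{Introduction}

In \textsc{Max Weight Independent Set} (\MWIS) the input is an $n$-vertex graph $G$ with weights $\weight\colon V(G)\to\mathbb{N}$, and the task is to find a heaviest set of pairwise nonadjacent vertices. A graph is \emph{$F$-free} if none of its induced subgraphs is isomorphic to $F$. We write $P_t$ for the path on $t$ vertices. The \emph{long claw} $S_{t,t,t}$ consists of three paths with $t$ edges each, glued at a common end, and $dS_{t,t,t}$ is the disjoint union of $d$ long claws.

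\paragraph*{State of the art.}
Alekseev~\cite{Alekseev} showed that \MWIS{} is \textsf{NP}-hard in $F$-free graphs unless $F$ is an induced subgraph of some $dS_{t,t,t}$. All the remaining cases are believed to be polynomial. This is known only for a few graphs $F$, such as the claw~\cite{Minty,Sbihi}, the fork~\cite{LM}, $P_5$~\cite{LVV}, and $P_6$~\cite{GKPP}.

Quasipolynomial algorithms are known in every case. For $P_t$-free graphs, Gartland and Lokshtanov~\cite{GL} achieved time $n^{\Oh(\log^3 n)}$, which Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski~\cite{PPR} lowered to $n^{\Oh(\log^2 n)}$. Gartland et al.~\cite{GLMPPR} handled $dS_{t,t,t}$-free graphs, with a much higher power of $\log n$ in the exponent.

For arbitrary $d$ and $t$, polynomial algorithms have so far needed the absence of large bicliques. Abrishami, Chudnovsky, Dibek, Pilipczuk, and Rz\k{a}\.zewski~\cite{ACDPR} gave one for $dS_{t,t,t}$-free graphs with no $K_{s,s}$ subgraph. Up to the choice of constants, this means excluding both a clique and an induced biclique. Chudnovsky and Rz\k{a}\.zewski~\cite{CR}, building on work of Hajebi and Spirkl~\cite{HS}, recently removed the assumption on cliques. The authors of~\cite{ACDPR} conjectured that the other assumption can be removed: \MWIS{} should be polynomial in $S_{t,t,t}$-free graphs of bounded clique number. Among paths, this was known only up to $P_7$~\cite{CCKPR}.

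\paragraph*{Our results.}
Our first theorem makes no additional assumption.

\begin{theorem}\label{thm:quasi}
For fixed $d$ and $t$, \MWIS{} can be solved in time $n^{\Oh(\log n)}$ in $dS_{t,t,t}$-free graphs.
\end{theorem}

A graph is \emph{split} if its vertices can be partitioned into a clique and an independent set. Let $K_r\vee K_{s,s}$ be the graph obtained by adding all edges between a copy of $K_r$ and a disjoint copy of $K_{s,s}$. The following is our main result.

\begin{theorem}\label{thm:main}
Fix $d$, $t$, and a graph $F$ such that
\begin{enumerate}
\item[(a)] $F$ is a split graph, or
\item[(b)] $F=K_r\vee K_{s,s}$ for some $r$ and $s$.
\end{enumerate}
Then \MWIS{} can be solved in polynomial time in graphs that are both $dS_{t,t,t}$-free and $F$-free.
\end{theorem}

Either part proves the conjecture of~\cite{ACDPR}. Part~(b) also contains the main theorems of~\cite{ACDPR} and~\cite{CR}; its proof uses two lemmas of~\cite{CR}. Part~(a) covers bull-free and gem-free graphs, for example, and every class of bounded VC-dimension. We do not obtain a polynomial algorithm for all $dS_{t,t,t}$-free graphs. Section~\ref{sec:conclusion} explains what is missing.

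\paragraph*{Our techniques.}
The algorithms of~\cite{ACDPR,CR} try every intersection of the solution with a separator. In the presence of large bicliques there can be too many such intersections. We instead use separators that \emph{avoid} the optimum solution, and we draw them from a precomputed list.

A family $\cC$ of subsets of $V(G)$ is a \emph{$(b,\epsilon)$-catalogue} of $G$ if it contains $N(u)\cap N(v)$ for all $u,v\in V(G)$ (possibly equal) and has the following property. For every nonempty independent set $I$, and every nonempty family $\cB$ of nonempty vertex sets of size at most $b$, there is $T\in\cC$ with $T\cap I=\emptyset$ such that one of the following holds:
\begin{enumerate}
\item[(C1)] $T$ \emph{hits} $\cB$, that is, $T$ intersects every member of $\cB$;
\item[(C2)] for some probability distribution on $\cB$, every vertex outside $T$ has a neighbor in the random member with probability at most $\epsilon$.
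\end{enumerate}

\begin{theorem}\label{thm:engine}
For all $d$ and $t$ there exist $b$, $\epsilon>0$, and an algorithm that, given a weighted $dS_{t,t,t}$-free graph and a $(b,\epsilon)$-catalogue $\cC$ of it, solves \MWIS{} in time polynomial in $n+|\cC|$.
\end{theorem}

We construct small catalogues from the minimax theorem and sampling. This follows the idea that Bousquet, Lagoutte, and Thomass\'e~\cite{BLT} used to separate cliques from independent sets in graphs excluding a split graph. A catalogue yields a dichotomy between anticomplete packings and cheap hitting sets, in analogy with the one proved by Hajebi and Spirkl~\cite{HS} for $K_{s,s}$-free graphs. As in~\cite{HS,CR}, we apply the dichotomy to long paths leaving a vertex and to bounded-size connections between vertices.

The algorithm of Theorem~\ref{thm:engine} is a dynamic program indexed by unions of boundedly many catalogue members, in the spirit of the container method~\cite{ACPRT}. The difficulty is to show that boundedly many members suffice. The usual device is to cut the boundary of a subproblem in half. This is not available here, because one catalogue member may be needed on both sides of a cut.

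Our main new idea is to sort boundary vertices by the length of an induced path that reaches them from outside. A part of the boundary that has become expensive can always be traded for vertices with longer paths, and the length of these paths is bounded (Lemma~\ref{lem:lower}). We then run the Gy\'arf\'as path argument~\cite{Gyarfas} towards the subproblems that the algorithm has failed to solve. Long paths are handled by cutting them into three pieces and applying the three-in-a-tree theorem, as in Majewski et al.~\cite{Majewski} and Bourneuf et al.~\cite{BMNP}.

\section{Preliminaries}

For $X\subseteq V(G)$, the set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. We identify vertex sets with the subgraphs they induce, and $\alpha(X)$ is the independence number of $X$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. Every graph on $\Ram(a,b)$ vertices has an independent set of size $a$ or a clique of size $b$.

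\subparagraph{Extended strip decompositions.}
An \emph{extended strip decomposition} $(H,\eta)$ of $G$ consists of a simple graph $H$ and a partition of $V(G)$ into possibly empty sets $\eta(x)$, $\eta(xy)$, $\eta(xyz)$, indexed by the vertices, edges, and triangles of $H$. Each $\eta(xy)$ has two distinguished subsets $\eta(xy,x)$ and $\eta(xy,y)$, its \emph{interfaces} at $x$ and at $y$. Interfaces of different edges at the same vertex are complete to each other. Any other edge of $G$ between different parts joins $\eta(x)$ to an interface at $x$, or joins $\eta(xyz)$ to the intersection of the two interfaces of a side of $xyz$. The \emph{particles} are the sets
\begin{gather*}
A_x=\eta(x),\qquad A_{xyz}=\eta(xyz),\qquad A^{\perp}_{xy}=\eta(xy)\setminus(\eta(xy,x)\cup\eta(xy,y)),\\
A^{x}_{xy}=\eta(x)\cup(\eta(xy)\setminus\eta(xy,y)),\qquad
A^{xy}_{xy}=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_{z}\eta(xyz).
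\end{gather*}
A vertex $v$ of $G$ is \emph{peripheral} if $\eta(xy,x)=\{v\}$ for some vertex $x$ of degree one in $H$. In the \emph{trivial} decomposition, $H$ has a single vertex. We use the next two results in the form given in~\cite[Section~2]{Majewski}.

\begin{theorem}[Chudnovsky and Seymour~\cite{CS}]\label{thm:tree}
Given a graph and three of its vertices, one can find in polynomial time either an induced tree containing all three, or an extended strip decomposition in which all three are peripheral.
\end{theorem}

\begin{theorem}[{Chudnovsky et al.~\cite[Lemma~6.8]{CPPT}}]\label{thm:three}
Consider an extended strip decomposition and three pairwise anticomplete induced paths, each with a peripheral end. Then every particle is anticomplete to one of the paths.
\end{theorem}

A \emph{selection} $\sigma$ assigns to some vertices $x$ of $H$ an incident edge $\sigma(x)$. Let $L_x$ be the union of the interfaces $\eta(xy,x)$ over all edges $xy$ not selected by $x$. The following particles are \emph{active}:
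\begin{itemize}
\item $A_x$, if $x$ selects no edge;
\item $A^\perp_{xy}$, $A^x_{xy}$, or $A^{xy}_{xy}$, according to whether $xy$ is selected by neither end, by $x$ only, or by both ends;
\item $A_{xyz}$, if no side of $xyz$ is selected by both of its ends.
\end{itemize}
Part (b) below is the reduction to matching from~\cite{CPPT}.

\begin{lemma}\label{lem:selection}
\emph{(a)} The active particles are pairwise anticomplete and partition $V(G)\setminus\bigcup_x L_x$. The neighborhood of each is contained in the union of at most three sets $L_x$.

\emph{(b)} Given a number $f(A)$ for every particle $A$, one can find in polynomial time a selection that maximizes the sum of $f$ over the active particles.
\end{lemma}
\begin{proof}
(a) The set $\eta(x)$ lies in exactly one active particle, namely $A_x$ or the active particle of the edge $\sigma(x)$. The active particle of $xy$ meets $\eta(xy)$ in $\eta(xy)\setminus(L_x\cup L_y)$. At most one side of a triangle is selected by both ends, so each $\eta(xyz)$ lies in exactly one active particle. This gives the partition.

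Now let $uv$ be an edge with $u$ in an active particle $A$ and $v\notin A$. Inspecting the permitted edges shows that $v\in L_x$ for some $x$ in the subscript of $A$. For instance, if $A=A^{xy}_{xy}$, $u\in\eta(xyz)$, and $v\in\eta(xz,x)$, then $v\in L_x$ because $\sigma(x)=xy$. The remaining assertions of (a) follow.

(b) For every edge $e=xy$, add to $H$ a vertex $t_e$ adjacent to $x$ and $y$. Selections correspond bijectively to matchings of the new graph: use $xy$ if both ends select $e$, and $xt_e$ if only $x$ does. Give $xt_e$ the weight $f(A^x_{xy})-f(A^\perp_{xy})-f(A_x)$. Give $xy$ the weight $f(A^{xy}_{xy})-f(A^\perp_{xy})-f(A_x)-f(A_y)-\sum_z f(A_{xyz})$. The value of a selection is then the value of the empty selection plus the weight of its matching.
\end{proof}

\subparagraph{VC-dimension.}
A set system \emph{shatters} a set $X$ if every subset of $X$ is the intersection of $X$ with a member of the system. The \emph{VC-dimension} is the largest size of a shattered set. We need the inequality of Vapnik and Chervonenkis~\cite{VC} in the following form; see~\cite[Theorem~12.5 and its proof]{DGL}.

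\begin{theorem}\label{thm:vc}
Let $\mathcal{R}$ be a set system on a finite set with a probability distribution $\mu$, and let $x_1,\ldots,x_M$ be independent samples from $\mu$. Let $\tau$ be the number of distinct sets $\{j: x_j\in R\}$ with $R\in\mathcal{R}$. For $\xi>0$, the probability that $\bigl||\{j:x_j\in R\}|/M-\mu(R)\bigr|>\xi$ for some $R\in\mathcal{R}$ is at most $8\,\mathbb{E}[\tau]\,e^{-M\xi^2/32}$.
\end{theorem}

If the VC-dimension is at most $\kappa$, where $1\leq\kappa\leq M$, then $\tau\leq(eM/\kappa)^\kappa$ by the Sauer--Shelah lemma. Hence $M=\Oh(\kappa)$ samples suffice for any fixed $\xi$ and any fixed failure probability.

Let $\kappa(G)$ be the largest size of a set $X\subseteq V(G)$ that is shattered by $\{N(y):y\in Y\}$ for some $Y\subseteq V(G)$, where at least one of $X$ and $Y$ is independent. Clearly $\kappa(G)\leq\log_2 n$. The next observation is standard.

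\begin{lemma}\label{lem:kappa}
For every bipartite graph $F_1$ and every split graph $F_2$, the parameter $\kappa$ is bounded on graphs that are $F_1$-free and $F_2$-free.
\end{lemma}
\begin{proof}
Let $f=\max(|V(F_1)|,|V(F_2)|)$ and $h=\Ram(2f,2f)$. Suppose first that $Y$ is independent and $|X|\geq h$. Take a clique or an independent set $X_0\subseteq X$ of size $2f$, and a subset $X_1\subseteq X_0$ of size $f$. Every subset of $X_1$ equals $N(y)\cap X_1$ for at least $2^f\geq 2f$ vertices $y\in Y$, and at least $f$ of these lie outside $X_1$. Hence $X_1\cup Y$ contains an induced $F_1$ or $F_2$.

Suppose now that $X$ is independent and $|X|\geq 2^h$. Label $2^h$ vertices of $X$ by the subsets of $\{1,\ldots,h\}$. Among the labelled vertices, let $y_j\in Y$ be adjacent to exactly those whose label contains $j$. Then the neighborhoods of vertices of $X$ shatter $\{y_1,\ldots,y_h\}$, and the first case applies.
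\end{proof}

\section{From a catalogue to an algorithm: Proof of Theorem~\ref{thm:engine}}\label{sec:engine}

We may assume that $t\geq 2$. Set
\[
m=9t^3+2,\qquad q=\max(d,\Ram(m,3t+1)),\qquad b=tm^2,\qquad \epsilon=\frac{1}{2bq^3},
\]
\[
c=m^2+(m+1)q,\qquad k=(10t+20)c.
\]
Replace the weight $\weight(v_j)$ of the $j$th vertex by $2^{n+1}\weight(v_j)+2^j$. All weights are now positive, different sets have different weights, and the optimum is also optimal for the old weights. Let $I$ be this unique optimum. It is a maximal independent set. We use $I$ only in the analysis.

For $S\subseteq V(G)$, let $\cost(S)$ be the least number of members of $\cC$, each disjoint from $I$, whose union contains $S$. If there are no such members, the cost is infinite. Cost is monotone and subadditive, and a set of finite cost is disjoint from $I$.

A set $Z\subseteq V(G)\setminus I$ is \emph{scattered} if it is independent and no two of its vertices have a common neighbor in $I$. By the definition of a catalogue, $N(i)$ has cost at most $1$ for $i\in I$. So does $N(z)\cap N(z')$ for a scattered pair $\{z,z'\}$.

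\subsection{Separators of small cost}

\begin{lemma}\label{lem:hit}
\emph{(a)} Let $\cB$ be a family of nonempty sets of size at most $b$, none of which induces a graph with an isolated vertex. If no $q$ members of $\cB$ are pairwise anticomplete, then some set of cost at most $q$ hits $\cB$.

\emph{(b)} If $G$ is $S_{t,t,t}$-free and $Z\subseteq V(G)\setminus I$ has no scattered subset of size $m$, then $\cost(Z)\leq q$.
\end{lemma}
\begin{proof}
In case (b), let $\cB$ be the family of singletons of $Z$. In both cases, suppose that no set of cost at most $q$ hits $\cB$. For $j=1,\ldots,q$, apply the catalogue property to the members of $\cB$ that avoid $T_1\cup\dots\cup T_{j-1}$, and call the resulting set $T_j$. By our assumption this subfamily is nonempty and (C1) fails. So (C2) provides a distribution on the subfamily.

Draw $B_1,\ldots,B_q$ independently from these $q$ distributions. The set $T_j$ avoids $I$ and every $B_{j'}$ with $j'>j$. So, conditionally on all the other sets, any given vertex of $I\cup\bigcup_{j'>j}B_{j'}$ has a neighbor in $B_j$ with probability at most $\epsilon$.

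(a) The probability that there is an edge between $B_j$ and $B_{j'}$ for some $j\neq j'$ is at most $q^2b\epsilon<1$. Members have no isolated vertices, so two members with no edge between them are disjoint. We obtain $q$ pairwise anticomplete members, a contradiction.

(b) Write $B_j=\{z_j\}$. For every $z\in Z$ fix a neighbor $i(z)\in I$. For every pair in $Z$ that has a common neighbor in $I$, fix one such neighbor $i(z,z')$. Each of the following events has probability at most $\epsilon$:
\begin{itemize}
\item for $j<j'$, the vertex $z_j$ is adjacent to $z_{j'}$;
\item for $j<j'$, the vertex $z_j$ is adjacent to $i(z_{j'})$, as happens whenever $z_j=z_{j'}$;
\item for distinct $j,j',j''$, the vertex $i(z_j,z_{j'})$ is defined and is adjacent to $z_{j''}$.
\end{itemize}
Since $(q^2+q^3)\epsilon<1$, some outcome avoids all these events. By Ramsey's theorem, either $m$ of the vertices $z_j$ form a scattered set, or $3t+1$ of them pairwise have common neighbors in $I$. In the second case these vertices and their fixed common neighbors induce $K_{3t+1}$ with every edge subdivided once. That graph contains an induced $S_{t,t,t}$. Both cases are contradictory.
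\end{proof}

By Lemma~\ref{lem:hit}(a), some union $S$ of at most $q$ members of $\cC$ avoids $I$ and hits all induced copies of $S_{t,t,t}$. The algorithm tries every union $S$ of at most $q$ members for which $G-S$ is $S_{t,t,t}$-free, solves the problem in $G-S$, and returns the best result. Restricting the members of $\cC$ to $G-S$ gives a catalogue of $G-S$. So \emph{for the rest of this section we assume that $G$ is $S_{t,t,t}$-free}.

\begin{lemma}\label{lem:split}
\emph{(a)} For every vertex $x$ there is a set $S_x$ of cost at most $q$ that meets $\{v_1,\ldots,v_t\}$ whenever $xv_1\ldots v_t$ is an induced path.

\emph{(b)} For every scattered set $Z$ of size $m$ there is a set $S_Z$ of cost at most $c$ such that every connected set disjoint from $Z\cup S_Z$ is anticomplete to some vertex of $Z$.
\end{lemma}
\begin{proof}
(a) Three pairwise anticomplete sets $\{v_1,\ldots,v_t\}$ would form an induced $S_{t,t,t}$ together with $x$. Apply Lemma~\ref{lem:hit}(a).

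(b) Let $S_1$ be the set of vertices with at least two neighbors in $Z$, so $\cost(S_1)\leq m^2$. Let $S_2=\bigcup_{z\in Z}S_z$. A \emph{link} between distinct $z,z'\in Z$ is the interior of an induced $z$--$z'$ path, provided that this interior has at most $t$ vertices and avoids $Z\cup S_1$. Every link has at least two vertices. A \emph{web} is a union of links, one for each pair in $Z$. A web has at most $b$ vertices and no isolated vertex.

Suppose that there are $3t$ pairwise anticomplete webs, and index them by the edges of $S_{t,t,t}$. Choose a uniformly random injection $\varphi\colon V(S_{t,t,t})\to Z$. For each edge $uv$, take the link between $\varphi(u)$ and $\varphi(v)$ from the web indexed by $uv$. At most $t$ vertices of $Z$ have a neighbor in this link. So for $u'\notin\{u,v\}$, the vertex $\varphi(u')$ has a neighbor in it with probability at most $t/(m-2)=1/(9t^2)$. There are fewer than $9t^2$ pairs $(uv,u')$, so for some $\varphi$ none of these adjacencies occurs. The image of $\varphi$ and the chosen links then induce a subdivision of $S_{t,t,t}$, a contradiction.

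By Lemma~\ref{lem:hit}(a), some set $S_3$ of cost at most $q$ hits all webs. Put $S_Z=S_1\cup S_2\cup S_3$. Suppose that a connected set $D$ avoids $Z\cup S_Z$ and contains a neighbor of every vertex of $Z$. For distinct $z,z'\in Z$, a shortest $z$--$z'$ path with interior in $D$ is induced. It has fewer than $t$ interior vertices because $D$ avoids $S_z$. Hence $D$ contains a web, which contradicts $D\cap S_3=\emptyset$.
\end{proof}

\subsection{The algorithm}

We first compute a list $\cE$ of extended strip decompositions, starting with the trivial decomposition of $G$. Consider any three pairwise anticomplete induced paths $v^j_0v^j_1\ldots v^j_t$, for $j=1,2,3$. Obtain $G'$ from $G$ by deleting every vertex outside these paths that is adjacent to some $v^j_\ell$ with $\ell<t$. In $G'$ each $v^j_0$ has degree one and each of $v^j_1,\ldots,v^j_{t-1}$ has degree two. So an induced tree of $G'$ through $v^1_0,v^2_0,v^3_0$ would contain $S_{t,t,t}$. Theorem~\ref{thm:tree} therefore returns a decomposition of $G'$ in which these three vertices are peripheral, and we add it to $\cE$.

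Let $\cS$ be the family of all unions of at most $3k$ members of $\cC$, including $\emptyset$. The algorithm maintains a \emph{pool} of independent sets, which initially consists of all singletons. For $X\subseteq V(G)$, define $\best(X)$ as follows: in each component $X'$ of $X$ take the heaviest set $J\cap X'$ with $J$ in the pool, and form the union of these sets.

In one \emph{round} we compute an independent set $J_S$ of $G-S$ for every $S\in\cS$. Let $C$ be a component of $G-S$. For every decomposition in $\cE$ of a graph containing $C$, and every selection in it, the set
\[
\bigcup_{A\text{ active}}\best(A\cap C)
\]
is independent. We call it a \emph{candidate} for $C$. Lemma~\ref{lem:selection}(b) finds the heaviest candidate, and $J_S$ is the union of the heaviest candidates over all $C$. At the end of the round, all sets $J_S$ join the pool.

The algorithm performs $n|\cS|+2$ rounds and outputs the last $J_\emptyset$. Its running time is polynomial in $n+|\cC|$. It remains to prove that the output is $I$.

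A \emph{territory} is a nonempty connected set $D$ with $N(D)\cap I=\emptyset$. Its \emph{order} is $\cost(N(D))$. For a territory $D$, the set $I\cap D$ is nonempty and is the unique heaviest independent subset of $D$.

For $S\in\cS$ disjoint from $I$ and a component $C$ of $G-S$, say that $(S,C)$ is \emph{finished} in a round if $J_S\cap C=I\cap C$ in that round. Because of the trivial decomposition, a finished pair stays finished. There are at most $n|\cS|$ pairs, so in some round $\rho\geq2$ no new pair becomes finished. Let $\cJ$ be the pool at the start of round $\rho$. A territory $D$ is \emph{bad} if no $J\in\cJ$ satisfies $J\cap D=I\cap D$.

If no component of $G$ is bad, then $J_\emptyset=I$ from round $\rho$ onwards. So it suffices to rule out bad components of $G$.

\begin{lemma}\label{lem:bad}
Let $D$ be a bad territory.
\begin{enumerate}
\item[(a)] We have $|D|\geq2$, and every territory containing $D$ is bad.
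\item[(b)] If $\cost(N(D)\cup S)\leq3k$, then some component of $D-S$ is a bad territory.
\item[(c)] Suppose that $D$ has order at most $3k$. Take a decomposition in $\cE$ of a graph containing $D$, and a selection for which every $L_x$ avoids $I$. Then for some active particle $A$, some component of $A\cap D$ is a bad territory.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate, as $\cJ$ contains all singletons. For (b) and (c), choose $\widehat S\in\cS$ that avoids $I$ and contains $N(D)\cup S$, where $S=\emptyset$ in (c). The set $D\setminus\widehat S$ is a union of components of $G-\widehat S$. The set $J_{\widehat S}$ from round $\rho-1$ belongs to $\cJ$, and both $J_{\widehat S}$ and $I$ avoid $\widehat S$. Since $D$ is bad, these two sets differ on some component $C\subseteq D$ of $G-\widehat S$. By the choice of $\rho$, the pair $(\widehat S,C)$ is not finished in round $\rho$. So $I\cap C$ is not a candidate for $C$ in that round.

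For (b), the candidate given by the trivial decomposition shows that $C$ is bad. The component of $D-S$ containing $C$ is a territory, and it is bad by (a).

For (c), Lemma~\ref{lem:selection}(a) shows that the active particles cover $I\cap C$. It also shows that, for active $A$, all components of $A\cap C$ and of $A\cap D$ are territories. If no component of any $A\cap C$ were bad, then the given selection would produce the candidate $I\cap C$. So one of them is bad, and (a) completes the proof.
\end{proof}

\subsection{Lowering the order of a bad territory}

Each use of Lemma~\ref{lem:bad} may increase the order of a bad territory. The next lemma brings the order back down to $k$. If $D$ is a connected set disjoint from $N[X]\cup R$, let $\reg(X,R,D)$ denote the component of $G-(N[X]\cup R)$ that contains $D$.

\begin{lemma}\label{lem:lower}
Let $|X|\leq 9t+11$ and $\cost(R)\leq10c$. Let $D_0$ be a bad territory of order at most $k+10c$ that is disjoint from $N[X]\cup R$. Then $\reg(X,R,D_0)$ contains a bad territory of order at most $k$.
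\end{lemma}
\begin{proof}
Put $S=R\cup\bigcup_{x\in X}S_x$, so that $\cost(S)\leq(9t+21)c$. Let $D$ be a territory and let $w\in N(D)$. A \emph{tail} of $w$ for $D$ is an induced path $v_0v_1\ldots v_\ell$ of length $\ell\geq1$ such that
\[
v_0\in X,\qquad v_\ell=w,\qquad v_1,\ldots,v_\ell\notin S,\qquad \{v_0,\ldots,v_{\ell-1}\}\text{ is anticomplete to }D.
\]
By the choice of the sets $S_x$, every tail has length at most $t-1$.

A \emph{state} consists of a bad territory $D\subseteq\reg(X,R,D_0)$ and a partition of $N(D)\setminus S$ into possibly empty sets $W_1,\ldots,W_{t-1}$, such that:
\begin{itemize}
\item every vertex of $W_\ell$ has a tail for $D$ of length at least $\ell$;
\item $\cost(W_1)\leq k+10c$, and $\cost(W_\ell)\leq2c$ for $\ell\geq2$.
\end{itemize}

\emph{A state exists.} Let $O$ be the set of vertices reachable from $X$ along paths whose vertices, other than the first, avoid $S\cup N(D_0)$. Then $X\subseteq O$, the set $O$ is anticomplete to $D_0$, and $N(O)\subseteq S\cup N(D_0)$. Let $D=\reg(O,R,D_0)$, which is contained in $\reg(X,R,D_0)$. We have $N(D)\subseteq N(O)\cup R\subseteq S\cup N(D_0)$. Hence $D$ is a territory, and it is bad because it contains $D_0$.

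Every $w\in N(D)\setminus S$ lies in $N(O)\cap N(D_0)$. A shortest path from $X$ to $w$ through $O$ is a tail of $w$. So we may take $W_1=N(D)\setminus S$.

\emph{A smallest state has order at most $k$.} Choose a state with $|D|$ minimum. Suppose that some $W_\ell$ has a scattered subset $Z$ of size $m$, and take $\ell$ as large as possible. Observe that
\[
\cost(N(D)\cup S\cup S_Z)\leq(9t+21)c+(k+10c)+2(t-2)c+c\leq3k.
\]
By Lemma~\ref{lem:bad}(b), some component $D'$ of $D-(S\cup S_Z)$ is bad. By Lemma~\ref{lem:split}(b), $D'$ is anticomplete to some $z\in Z$.

Let $O'$ consist of $z$ and all components of $D-(S\cup S_Z)$ that contain a neighbor of $z$. Then $O'$ is anticomplete to $D'$, and $N(O')\cap D\subseteq S\cup S_Z$. Let $D''$ be the component of $D-N[O']$ that contains $D'$. Since
\[
N(D'')\subseteq N(D)\cup(N(O')\cap D)\subseteq N(D)\cup S\cup S_Z,
\]
the set $D''$ is a territory, and it is bad. Moreover $D''\subsetneq D$, because $z$ has a neighbor in $D$.

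Let $W=(N(D'')\cap D)\setminus S$, so that $W\subseteq S_Z\cap N(O')$. For $w\in W$, take a tail of $z$ for $D$ of length at least $\ell$, and append a shortest $z$--$w$ path with interior in $O'$. The old tail without $z$ is anticomplete to $D$, and the new vertices lie in $D\setminus S$. So the resulting path is induced, and it is a tail of $w$ for $D''$ of length at least $\ell+1$. In particular, $W=\emptyset$ if $\ell=t-1$.

Intersect every $W_j$ with $N(D'')$ and, if $\ell<t-1$, add $W$ to $W_{\ell+1}$. Old tails remain tails for $D''$. By the maximality of $\ell$ and Lemma~\ref{lem:hit}(b), the old set $W_{\ell+1}$ had cost at most $c$. So the new one has cost at most $2c$. We have obtained a state with a smaller territory, a contradiction.

Thus no $W_\ell$ has a scattered subset of size $m$, and each has cost at most $c$ by Lemma~\ref{lem:hit}(b). The order of $D$ is therefore at most $(9t+21)c+(t-1)c=k$.
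\end{proof}

\subsection{Separating a bad territory from a long path}

Lemma~\ref{lem:lower} keeps a bad territory away from a bounded set $X$. We will need to keep it away from an induced path of arbitrary length.

\begin{lemma}\label{lem:path}
Let $D$ be a bad territory of order at most $k+c$ that is anticomplete to an induced path $P$. Then there are a set $X\subseteq V(P)$ with $|X|\leq9t+11$, a set $R$ with $\cost(R)\leq9c$, and a bad territory $D'\subseteq D\setminus R$ of order at most $k+10c$, such that $\reg(X,R,D')$ is anticomplete to $P$.
\end{lemma}
\begin{proof}
Let $E\subseteq D$ be a bad territory and let $Q$ be a possibly empty subpath of $P$. Say that $Q$ is \emph{avoidable in $E$} if there are
\begin{itemize}
\item a set $X\subseteq V(P)$ with $|X|\leq3t+3$,
\item a set $R$ with $\cost(R)\leq3c$, and
\item a bad component $E'$ of $E-R$,
\end{itemize}
such that $\reg(X,R,E')$ is anticomplete to $Q$. We call $(X,R,E')$ a \emph{witness}.

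A subpath with at most $t+1$ vertices is always avoidable, with witness $(V(Q),\emptyset,E)$. Moreover, if $Q$ is avoidable in $E$, then it is avoidable in every territory $E^+$ with $E\subseteq E^+\subseteq D$. Indeed, the component of $E^+-R$ containing $E'$ is bad by Lemma~\ref{lem:bad}(a), and it lies in $\reg(X,R,E')$.

\begin{claim}
Let $E\subseteq D$ be a bad territory of order at most $3k$. If $P$ is partitioned into three consecutive subpaths $Q_1,Q_2,Q_3$, then one of them is avoidable in $E$.
\end{claim}
\begin{proof}[Proof of Claim]
We may assume that each $Q_j$ has at least $t+2$ vertices. Let $Q_j^-$ be $Q_j$ without its last vertex. Let $(H,\eta)\in\cE$ be the decomposition of the graph $G'$ defined by the first $t+1$ vertices of each $Q_j$. Let $X$ consist of the first $t$ vertices and the last vertex of each $Q_j$. The graph $G'$ contains $G-N[X]$, and hence contains $E$. It also contains the paths $Q_j^-$, which are pairwise anticomplete and start at peripheral vertices.

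We define a selection at each $x\in V(H)$. The idea of sparing one exceptional interface comes from~\cite{CR}.
\begin{itemize}
\item If some interface at $x$ contains a vertex $i\in I$, select its edge. Then $L_x\subseteq N(i)$.
\item Otherwise, if some interface at $x$ contains a scattered pair $\{z,z'\}$, select its edge. Then $L_x\subseteq N(z)\cap N(z')$.
\item Otherwise select nothing. Then $L_x$ avoids $I$. It has no scattered pair, because different interfaces at $x$ are complete to each other.
\end{itemize}
In each case $\cost(L_x)\leq c$; in the last case this follows from Lemma~\ref{lem:hit}(b).

Lemma~\ref{lem:bad}(c) gives an active particle $A$ and a bad component $E'$ of $A\cap E$. Let $R$ be a union of at most three sets $L_x$ that contains the neighborhood of $A$ in $G'$. Then $E'$ is a component of $E-R$, and $\reg(X,R,E')\subseteq A$. By Theorem~\ref{thm:three}, $A$ is anticomplete to some $Q_j^-$. The last vertex of $Q_j$ belongs to $X$, so $\reg(X,R,E')$ is anticomplete to all of $Q_j$.
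\end{proof}

Let $Q_1$ be the longest initial segment of $P$ that is avoidable in $D$, with witness $(X_1,R_1,D_1)$. Let $p_1$ be the next vertex of $P$, if there is one. In the part of $P$ after $p_1$, let $Q_2$ be the longest initial segment that is avoidable in $D_1$, with witness $(X_2,R_2,D_2)$. Let $p_2$ be the next vertex, if there is one, and let $Q_3$ be the rest of $P$.

The path $Q_3$ is avoidable in $D_2$. This is clear if $Q_3$ is empty. Otherwise, by the maximality of $Q_1$ and $Q_2$ and the monotonicity noted above, neither $Q_1p_1$ nor $Q_2p_2$ is avoidable in $D_2$. As $D_2$ has order at most $k+7c$, the Claim applies. Let $(X_3,R_3,D')$ be a witness for $Q_3$.

Take $R=R_1\cup R_2\cup R_3$, and let $X$ be $X_1\cup X_2\cup X_3$ together with those of $p_1,p_2$ that exist. The territory $D'$ has order at most $k+10c$. The set $\reg(X,R,D')$ is contained in the region of each of the three witnesses and is anticomplete to $p_1$ and $p_2$. So it is anticomplete to $P$.
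\end{proof}

\subsection{No component is bad}

Let $C$ be a connected set. A vertex of $N(C)$ is \emph{universal for $C$} if it has a neighbor in every bad territory $D\subseteq C$ of order at most $k+c$. A \emph{position} is a pair $(P,C)$, where $P$ is a possibly empty induced path and $C$ is a connected set anticomplete to $P$, such that:
\begin{itemize}
\item $C$ contains a bad territory of order at most $k$;
\item every vertex of $N(C)$ has a neighbor on $P$ or is universal for $C$.
\end{itemize}
A bad component of $G$ forms a position with the empty path. So it suffices to show that there are no positions.

Suppose otherwise, and choose a position $(P,C)$ that minimizes $|C|$ and, subject to this, $|V(P)|$. Let $D_0\subseteq C$ be a bad territory of order at most $k$. Let $U$ be the set of vertices universal for $C$. Then $U\subseteq N(D_0)$, so $U$ avoids $I$.

If $U$ had a scattered subset $Z$ of size $m$, then Lemma~\ref{lem:bad}(b) would give a bad component of $D_0-S_Z$. This component has order at most $k+c$, and by Lemma~\ref{lem:split}(b) it is anticomplete to a vertex of $Z$. That contradicts universality. Hence $\cost(U)\leq c$ by Lemma~\ref{lem:hit}(b).

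Next we find a vertex $w\in N[C]$ such that $Pw$ is an induced path and some bad territory $D\subseteq C$ of order at most $k+c$ is anticomplete to $w$.
\begin{itemize}
\item If $P$ is empty, take $w\in I\cap D_0$, and let $D$ be a bad component of $D_0-N(w)$. By Lemma~\ref{lem:bad}(a) we have $D\neq\{w\}$, so $D$ is anticomplete to $w$.
\item If $P$ is nonempty, then deleting its last vertex does not yield a position. So there is a non-universal vertex $w\in N(C)$ whose only neighbor on $P$ is the last vertex. The territory $D$ exists because $w$ is not universal.
\end{itemize}

Let $C'$ be the component of $C-N[w]$ that contains $D$. Then $C'\subsetneq C$, and $C'$ is anticomplete to $Pw$. Every vertex of $N(C')$ has a neighbor on $Pw$ or belongs to $U$. In the latter case it is universal for $C'$.

Apply Lemma~\ref{lem:path} to $D$ and $Pw$, obtaining $X$, $R$, and $D'$. The connected set $\reg(X,R\cup U,D')$ is anticomplete to $Pw$ and avoids $U$, so it avoids $N(C')$. It contains $D'\subseteq C'$, and therefore it is contained in $C'$. By Lemma~\ref{lem:lower} it contains a bad territory of order at most $k$. Thus $(Pw,C')$ is a position, which contradicts the choice of $C$.

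This proves Theorem~\ref{thm:engine}.

\section{Catalogues from sampling: Proof of Theorems~\ref{thm:quasi} and~\ref{thm:main}(a)}\label{sec:vc}

For a sequence $\mathbf{y}$ of vertices and an integer $\theta$, the \emph{threshold set} $\Thr(\mathbf{y},\theta)$ consists of the vertices adjacent to at least $\theta$ terms of $\mathbf{y}$, counted with multiplicity. Its \emph{length} is the length of $\mathbf{y}$. Each set $N(u)\cap N(v)$ is a threshold set, and so is $N(X)$ for every independent set $X$.

Let $I$ and $\cB$ be as in the definition of a catalogue. Write every member of $\cB$ as a $b$-tuple, repeating vertices if necessary. A sequence $B_1,\ldots,B_M$ of members, with $M\geq1$, is \emph{light} if every vertex of $I$ is adjacent to at most $\epsilon M$ terms of its concatenation $\mathbf{y}$. In that case the set $T=\Thr(\mathbf{y},\lfloor\epsilon M\rfloor+1)$ avoids $I$. It also satisfies (C2) for the distribution that picks a uniformly random term of the sequence.

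\begin{lemma}\label{lem:catalogue}
For all $b$ and $\epsilon>0$ there is a constant $a$ such that the following holds. If $\kappa\geq\max(1,\kappa(G))$, then the threshold sets of length at most $a\kappa$ form a $(b,\epsilon)$-catalogue of $G$.
\end{lemma}
\begin{proof}
Let $\delta=\epsilon/(2b)$. Consider the game in which one player picks $i\in I$, the other picks $B\in\cB$, and the first player wins if $N(i)$ meets $B$. By the minimax theorem, one of the following two cases holds.

\emph{Some distribution $\lambda$ on $I$ wins against every $B$ with probability at least $\delta$.} Then every $B$ contains a vertex $v$ with $\lambda(N(v))\geq\delta/b$. The sets $N(v)\cap I$ form a system of VC-dimension at most $\kappa$. By Theorem~\ref{thm:vc}, some $X\subseteq I$ of size $\Oh(\kappa)$ meets all those of measure at least $\delta/b$. Then $N(X)$ avoids $I$ and satisfies (C1).

\emph{For some distribution on $\cB$, every $i\in I$ wins with probability less than $\delta$.} Let $\mu_p$ be the distribution of the $p$th coordinate of the random member. Then $\mu_p(N(i))<\delta$ for all $i\in I$. The system $\{N(i):i\in I\}$ has VC-dimension at most $\kappa$. Draw $M=\Oh(\kappa)$ members independently, and apply Theorem~\ref{thm:vc} to each coordinate with $\xi=\delta$ and failure probability less than $1/b$. With positive probability, every $i\in I$ is adjacent to at most $2\delta M$ terms in each coordinate. The sequence is then light, which gives (C2).
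\end{proof}

This catalogue can be listed in time $n^{\Oh(\kappa)}$. By Theorem~\ref{thm:engine}, \MWIS{} in $dS_{t,t,t}$-free graphs can therefore be solved in time $n^{\Oh(\kappa)}$. Taking $\kappa=\lceil\log_2 n\rceil$ proves Theorem~\ref{thm:quasi}. Since $dS_{t,t,t}$ is bipartite, Lemma~\ref{lem:kappa} allows a constant $\kappa$ when a split graph is also excluded. This proves Theorem~\ref{thm:main}(a).

\section{Excluding a clique joined to a biclique: Proof of Theorem~\ref{thm:main}(b)}

In this section $G$ is $dS_{t,t,t}$-free and $(K_r\vee K_{s,s})$-free, where we may assume $r\geq1$ and $s\geq2$. Constants may depend on $d,t,r,s$. The parameter $\kappa(G)$ is now unbounded. We compensate by adding sets of bounded independence number to the catalogue.

\subsection{Covering sets of small independence number}

The following statement is obtained by applying Lemma~3.3 of~\cite{CR} to the induced copies of $S_{t,t,t}$, and then Lemma~3.6 of~\cite{CR} to the graph that remains.

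\begin{theorem}[Chudnovsky and Rz\k{a}\.zewski~\cite{CR}]\label{thm:cr}
For fixed $d,t,s$ there are a constant $a_0$ and a polynomial-time algorithm for the following task. Given a graph $G'$ that is $dS_{t,t,t}$-free and $K_{s,s}$-free, and a set $U\subseteq V(G')$, find a set $X$ with $\alpha(X)\leq a_0$ and an extended strip decomposition of $G'-X$ in which every particle contains at most $|U|/2$ vertices of $U$.
\end{theorem}

\begin{lemma}\label{lem:containers}
For every $a$ there is $a'$ such that the following holds. One can compute in polynomial time a family $\cZ$ of sets of independence number at most $a'$ such that every $Z\subseteq V(G)$ with $\alpha(Z)\leq a$ lies in a member of $\cZ$.
\end{lemma}
\begin{proof}
It is enough to find a polynomial family of sets of bounded independence number such that every such $Z$ is covered by boundedly many members. We then take unions.

\emph{Case 1: $G$ is $K_{s,s}$-free.} We use a recursion similar to that of~\cite{CR}. Put $h=a_0+3s$. We build a rooted forest whose nodes are connected sets $D$ with $\alpha(N(D))\leq4h+2$. Its roots are the components of $G$.

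Given a node $D$, let $U$ be a largest independent subset of $N(D)$, and apply Theorem~\ref{thm:cr} to $G$ and $U$. At each $x\in V(H)$, at most one interface has independence number at least $s$. Select its edge if it exists. Then $\alpha(L_x)<s$ for every $x$, so every active particle $A$ satisfies $\alpha(N_G(A))\leq h$. Let $L=\bigcup_xL_x$ and pick $v\in D$. The children of $D$ are the components of $D-(X\cup L\cup\{v\})$.

A child $D'$ lies in an active particle $A$, and $N(D')\subseteq\{v\}\cup N(A)\cup(N(D)\cap A)$. The union of $U\setminus N[A]$ with any independent subset of $N(D)\cap A$ is independent. By the maximality of $U$,
\[
\alpha(N(D)\cap A)\leq|U\cap N[A]|\leq|U|/2+h\leq3h+1.
\]
Hence $\alpha(N(D'))\leq4h+2$, as required. Different nodes pick different vertices $v$, so there are at most $n$ nodes. For each node, put $N(D)\cup X\cup\{v\}$ and all the sets $L_x$ into the family.

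Given a nonempty set $Z$, take a deepest node $D$ that meets $Z$. Then $Z\cap D\subseteq X\cup L\cup\{v\}$. Choose $z\in Z\cap D$, taking $z\in L$ if possible. If $z\notin L$, then $Z\cap N[z]\subseteq N(D)\cup X\cup\{v\}$. If $z\in L$, say $z\in\eta(xy)$, then we also have to cover $N[z]\cap L$. This set lies in $L_x\cup L_y\cup L_{x'}\cup L_{y'}$, where $xx'$ and $yy'$ are the edges selected by $x$ and $y$, if any. So five members cover $Z\cap N[z]$. Since $\alpha(Z\setminus N[z])<\alpha(Z)$, induction shows that $5a$ members cover $Z$.

\emph{Case 2: the general case.} The common neighborhood of every $r$-vertex clique is $K_{s,s}$-free. Take the families given by Case~1 for all these common neighborhoods, together with all singletons. We argue by induction on $a$, the case $a=0$ being trivial.

If $Z$ has no clique of size $ar+1$, then $|Z|$ is bounded by Ramsey's theorem. Otherwise let $Y\subseteq Z$ be such a clique. The vertices of $Z$ with at least $r$ neighbors in $Y$ include $Y$ itself. They lie in $\binom{ar+1}{r}$ of the common neighborhoods, so boundedly many members cover them. The rest of $Z$ has independence number less than $a$, because an independent set of size $a$ in it could be extended by a vertex of $Y$.
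\end{proof}

\subsection{Sampling up to sets of small independence number}

By Lemma~\ref{lem:kappa}, there is a constant $\kappa_0\geq1$ that bounds $\kappa$ on all $K_{r+3}$-free induced subgraphs of $G$. The next two lemmas let us run the two cases of Lemma~\ref{lem:catalogue} inside such subgraphs.

\begin{lemma}\label{lem:net}
For every $\delta>0$ there is $a$ with the following property. Let $\lambda$ be a probability distribution on an independent set $I$, and let $Z=\{v:\lambda(N(v))\geq\delta\}$. Then some $X\subseteq I$ satisfies $|X|\leq a$ and $\alpha(Z\setminus N(X))\leq a$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:vc} there is $M_0$ such that, in every system of VC-dimension at most $\kappa_0$, some $M_0$ points meet all sets of measure at least $\delta/2$. Choose $M$ large in terms of $M_0$ and $\delta$, and then $M_1$ large in terms of $M$. Suppose that for every $X\subseteq I$ with $|X|\leq M_0$, the set $Z\setminus N(X)$ contains an independent set $J(X)$ of size $2M_1$. We derive a contradiction, so that $a=2M_1$ works.

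Draw $x_1,\ldots,x_M$ independently from $\lambda$. For an $M_0$-element set $\Lambda\subseteq\{1,\ldots,M\}$, put $X_\Lambda=\{x_j:j\in\Lambda\}$. Condition on the terms indexed by $\Lambda$. By Hoeffding's inequality, each vertex of $J(X_\Lambda)$ is adjacent to fewer than $\delta M/2$ terms with probability $e^{-\Omega(M)}$, where the implicit constant depends only on $\delta$. By Markov's inequality, this happens to half or more of $J(X_\Lambda)$ with at most twice that probability.

There are at most $M^{M_0}$ sets $\Lambda$. So we can fix an outcome in which every $\Lambda$ has an independent set $J_\Lambda$ of $M_1$ vertices, each adjacent to at least $\delta M/2$ terms and to no vertex of $X_\Lambda$.

As $M_1$ is large, we can make the sets $J_\Lambda$ disjoint and then apply the bipartite Ramsey theorem to each pair. This shrinks them to sets of size $s$ that are pairwise complete or anticomplete. No $r+2$ of them are pairwise complete, since $G$ is $(K_r\vee K_{s,s})$-free. Pick one vertex $z_\Lambda$ from each set. These vertices together with $I$ induce a $K_{r+3}$-free graph.

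Hence the sets $\{j: x_j\in N(z_\Lambda)\}$ form a system of VC-dimension at most $\kappa_0$ on $\{1,\ldots,M\}$, and each has size at least $\delta M/2$. So some $M_0$-element set $\Lambda$ meets all of them. But $z_\Lambda$ has no neighbor in $X_\Lambda$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sparse}
For every $\gamma>0$ there is $a$ with the following property. Let $\mu$ be a probability distribution on $V(G)$ and let $W\subseteq V(G)$. Suppose that $\mu(Z)<\gamma/4$ for all $Z\subseteq W$ with $\alpha(Z)\leq a$. Then $r+2$ independent samples from $\mu$ form a copy of $K_{r+2}$ inside $W$ with probability less than $\gamma$.
\end{lemma}
\begin{proof}
Let $h=\lceil4s/\gamma\rceil$ and $a=h+s\binom{h}{s}$, and suppose that the conclusion fails. By averaging over the first $r$ samples, some $r$-vertex clique has a set $W'$ of common neighbors in $W$ such that two samples form an edge inside $W'$ with probability at least $\gamma$.

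The vertices $v\in W'$ with $\mu(N(v)\cap W')\geq\gamma/2$ have total measure at least $\gamma/2$. So they include an independent set $J$ of size $h$. We have $\sum_{u\in W'}\mu(u)\,|N(u)\cap J|\geq h\gamma/2$. Vertices with fewer than $s$ neighbors in $J$ contribute at most $s\leq h\gamma/4$ to this sum. Hence the set $Z$ of vertices of $W'$ with at least $s$ neighbors in $J$ has measure at least $\gamma/4$. But $W'$ is $K_{s,s}$-free, so $\alpha(Z)\leq s\binom{h}{s}$, a contradiction.
\end{proof}

\subsection{The catalogue}

Fix $b$ and $\epsilon$ from Theorem~\ref{thm:engine}, and let $\xi=\epsilon/(2b)$. Choose $M\geq\kappa_0$ such that
\[
8\bigl((eM/\kappa_0)^{\kappa_0}+1\bigr)e^{-M\xi^2/32}<1/b .
\]
Let $\gamma=2^{-M}M^{-r-2}$ and $\delta=\min(\xi,\gamma/4)$. Let $a_1$ be the constant of Lemma~\ref{lem:sparse} for $\gamma$.

Given $I$ and $\cB$, consider the following game. The first player picks either a set $N(i)$ with $i\in I$, or a set $Z\subseteq V(G)\setminus I$ with $\alpha(Z)\leq a_1$. The second player picks $B\in\cB$. The first player wins if the two sets meet. The minimax theorem again leaves two cases.

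\emph{Some mixed strategy wins against every $B$ with probability at least $\delta$.} Then every $B$ has a vertex in $Z_1\cup Z_2$, where these sets are defined as follows. The set $Z_1$ consists of the vertices covered by a set of the first kind with probability at least $\delta/(2b)$, and $Z_2$ is defined in the same way for sets of the second kind. Both $Z_1$ and $Z_2$ avoid $I$.

A set of the second kind covers at most $a_1$ vertices of any independent set, so $\alpha(Z_2)\leq2ba_1/\delta$. If $Z_1\neq\emptyset$, condition the strategy on picking a set of the first kind and apply Lemma~\ref{lem:net}. This gives a set $X\subseteq I$ of bounded size for which $\alpha(Z_1\setminus N(X))$ is bounded. Thus $\cB$ is hit by $N(X)\cup Z^*$, where $Z^*$ avoids $I$, and both $|X|$ and $\alpha(Z^*)$ are at most a constant $a_2$.

\emph{For some distribution on $\cB$, every choice of the first player wins with probability less than $\delta$.} Draw $M$ members independently, and consider one coordinate. Its distribution satisfies the hypothesis of Lemma~\ref{lem:sparse} with $W=V(G)\setminus I$. So the $M$ vertices in this coordinate contain a $K_{r+2}$ outside $I$ with probability at most $M^{r+2}\gamma=2^{-M}$.

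If they do not, then together with $I$ they induce a $K_{r+3}$-free graph, and the number $\tau$ for the system $\{N(i):i\in I\}$ is at most $(eM/\kappa_0)^{\kappa_0}$. Since always $\tau\leq2^M$, we get $\mathbb{E}[\tau]\leq(eM/\kappa_0)^{\kappa_0}+1$. By Theorem~\ref{thm:vc} and the choice of $M$, with positive probability every $i\in I$ is adjacent to at most $(\delta+\xi)M\leq\epsilon M/b$ terms in each of the $b$ coordinates. So there is a light sequence of length $M$.

\medskip
Let $\cZ$ be the family from Lemma~\ref{lem:containers} for $a=a_2$. Let $\cC$ consist of all sets $T\cup(Z\setminus Y)$, where $T$ is a threshold set of length at most $\max(2,a_2,bM)$, the set $Z$ belongs to $\cZ\cup\{\emptyset\}$, and $Y$ is an independent subset of $Z$. Members of $\cZ$ have bounded independence number, so $\cC$ can be listed in polynomial time.

In the first case above, take $T=N(X)$, a set $Z\supseteq Z^*$, and $Y=Z\cap I$; this gives (C1). In the second case the light sequence gives (C2). Hence $\cC$ is a $(b,\epsilon)$-catalogue, and Theorem~\ref{thm:main}(b) follows from Theorem~\ref{thm:engine}.

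\section{Conclusion}\label{sec:conclusion}

The existence of a polynomial algorithm for all $dS_{t,t,t}$-free graphs remains open. In our approach the only superpolynomial quantity is the size of the catalogue. By Theorem~\ref{thm:engine}, the following statement would therefore complete the classification of \MWIS{} in $F$-free graphs.

\begin{conjecture}
For all $d,t,b$ and $\epsilon>0$, a $(b,\epsilon)$-catalogue of a $dS_{t,t,t}$-free graph can be computed in polynomial time.
\end{conjecture}

A proof would have to use the excluded graph. To see this, let $\epsilon<1/2$, let $I$ be a maximal independent set, and let $\cB$ consist of the singletons of a clique disjoint from $I$. Under (C2), no vertex of the clique is drawn with probability more than $\epsilon$, since it has a neighbor in $I$. So both (C1) and (C2) force $T$ to contain the clique. A catalogue thus separates cliques from independent sets, and by a theorem of G\"o\"os~\cite{Goos} this needs superpolynomially many sets in general graphs. A natural first step is to decide whether polynomially many sets suffice for this separation in $P_t$-free graphs.

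\end{document}
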